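\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
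\newcommand{\bw}{\mathbf{w}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\ve}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Two quadratic points]{Two quadratic points and a conjecture of Harpaz and Wittenberg}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Harpaz and Wittenberg on locally split values for two quadratic polynomials and any number of linear polynomials over $\QQ$. The fibration method therefore applies to pencils of rationally connected varieties with arbitrary non-split fibres over two quadratic points and any number of rational points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We prove a new case of a conjecture of Harpaz and Wittenberg \cite[Conj.~9.1]{HW}, with the following consequence for rational points in pencils.

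\begin{theorem}\label{t:fib}
Let $Y$ be a smooth, proper, geometrically irreducible variety over $\QQ$ and let $f:Y\to\PP^1_\QQ$ be a dominant morphism whose geometric generic fibre is rationally connected. Suppose that the closed points with non-split fibre consist of any number of rational points and at most two points of degree $2$. If $Y_c(\QQ)$ is dense in $Y_c(\mathbf A_\QQ)^{\operatorname{Br}(Y_c)}$ for all rational points $c$ of some Hilbert subset of $\PP^1_\QQ$, then $Y(\QQ)$ is dense in $Y(\mathbf A_\QQ)^{\operatorname{Br}(Y)}$.
\end{theorem}

A fibre is split if it contains a geometrically integral open subset, and the rank of $f$ is the total degree of the points with non-split fibre. Browning and Schindler \cite[Thm.~1.1]{BS} reached the same conclusion when the rank is at most $3$ and some non-split fibre lies over a rational point. This allows one quadratic point together with one rational point. The case of rational points alone follows from work of Matthiesen \cite{Ma}, building on \cite{BM}; see \cite[Thm.~9.28]{HW}. Harpaz, Wei and Wittenberg \cite{HWW} treat rank at most $2$ over any number field. They and Shute \cite{Sh} obtain further cases under conditions on the fields which split the fibres. Very recently, Achenjang and Woo \cite{AW} allowed one imaginary quadratic point and any number of rational points, for a restricted class of fibrations that includes diagonal conic bundles. In Theorem \ref{t:fib} there are two quadratic points, which may be real or imaginary, the rank is unbounded, and the splitting fields are arbitrary.

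For example, let $K$ be any number field and let $P\in\QQ[t]$ be a product of linear and quadratic factors, with at most two distinct monic irreducible quadratic factors. By Theorem \ref{t:fib} and Sansuc's theorem on torsors under tori \cite{Sa}, the Brauer--Manin obstruction controls the Hasse principle and weak approximation on smooth proper models of
\[
P(t)=N_{K/\QQ}(x).
\]
The same holds for every conic bundle over $\PP^1_\QQ$ whose degenerate fibres are placed as in the theorem.

The arithmetic statement behind Theorem \ref{t:fib} is the following case of \cite[Conj.~9.1]{HW}.

\begin{theorem}\label{t:HW}
Let $P_1,\dots,P_n\in\QQ[t]$ be distinct monic irreducible polynomials of degree at most $2$, at most two of which are quadratic. Let $a_i$ be the class of $t$ in $K_i=\QQ[t]/(P_i)$, let $L_i/K_i$ be a finite extension and let $b_i\in K_i^*$. Let $S$ be a finite set of places containing $\infty$ and the primes above which some $b_i$ is not a unit or some $L_i/K_i$ ramifies. For $v\in S$ let $t_v\in\QQ_v$ be such that $t_v-a_i\in b_iN_{L_i/K_i}(L_i\otimes\QQ_v)^*$ for all $i$.

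Then there is $t_0\in\QQ$, arbitrarily close to $t_v$ for $v\in S$, with the following property. If $\fp$ is a prime of $K_i$ not above $S$ at which $t_0-a_i$ has positive valuation, then $L_i$ has a prime of degree $1$ over $\fp$.
\end{theorem}

The full conjecture allows any polynomials over any number field. We do not reach three quadratic points or points of higher degree, and we work only over $\QQ$.

Let us describe the proof. A quadratic point gives an action of a quadratic field on $\QQ^2$, and the condition at that point is preserved under multiplication by norms. With one quadratic point this structure can be removed by Cauchy's inequality, as in \cite{BHB,FH,GS}. Two such actions do not commute. We alternate them in a random walk on a graph whose vertices carry a lattice and a long list of small primes. Graphs built from multiplication by small primes are familiar from work on two-point correlations \cite{Ta,HR,OAI}, which suggested this device.

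In suitable coordinates each step of our walk is a shear $(x,z)\mapsto(x+Nz,z)$. We show that the walk damps all but very few frequencies in $x$, and that no single frequency carries much of the error term. For the linear forms we close up the walk into configurations of bounded size. These are handled by concatenation and the inverse theorem for the Gowers norms, following the strategy of Green and Sawhney \cite{GS}.

Theorem \ref{t:fib} is deduced in \S\ref{s:2}, and the counting problem is set up in \S\ref{s:3}. Our weights are approximated in \S\ref{s:4}. The walk is studied in \S\ref{s:5} and used in \S\ref{s:6}. The main term is treated in \S\ref{s:7}.

\section{Theorem \ref{t:HW} implies Theorem \ref{t:fib}}\label{s:2}

We argue as in \cite[\S2]{BS}. Choose a coordinate for which $f^{-1}(\infty)$ is split. Let $\Sigma\subset\mathbb A^1_\QQ$ be a finite closed set which contains the points with non-split fibre and at least one rational point. Hypotheses (1), (2) and (4) of \cite[Cor.~9.23]{HW} hold for $f$, as in the proof of \cite[Cor.~9.25]{HW}. By \cite[Cor.~9.24]{HW}, the conclusion of Theorem \ref{t:fib} then follows from \cite[Conj.~9.1]{HW} for the polynomials defining $\Sigma$. We can take $\Sigma$ to consist of rational points and at most two quadratic points, so Theorem \ref{t:HW} applies.

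\section{From split values to counting}\label{s:3}

\subsection{An integral formulation}
By adding polynomials that vanish at no $t_v$, with $L_i=K_i$ and $b_i=1$, we may assume that $K_1,K_2$ are quadratic, that $n\ge3$, and that $K_i=\QQ$ for $i\ge3$. Embed all the $L_i$ in a totally imaginary Galois extension $L/\QQ$. Call a prime \emph{split} if it splits completely in $L$. Fix an integer $M$ with the following properties: it is divisible by the primes ramified in $L$; one has $L\cap\QQ^{\rm ab}\subset\QQ(\mu_M)$; and for $p\mid M$, every element of $\fo_{K_i}\otimes\ZZ_p$ congruent to $1$ modulo $M$ is the norm of a unit of $\fo_L\otimes\ZZ_p$.

\begin{proposition}\label{p:main}
Let $\ell_i:\ZZ^2\to\fo_{K_i}$ be additive maps and put $\Phi_i=N_{K_i/\QQ}\circ\ell_i$. Assume that $\Phi=\Phi_1\cdots\Phi_n$ has non-zero discriminant and no fixed prime divisor. Let $M\mid M_1$ and let $\bv_0\in\ZZ^2$ satisfy $\ell_i(\bv_0)\equiv1\bmod M$ and $(\Phi(\bv_0),M_1)=1$. Let $\bv_\infty\in\RR^2$ be non-zero, with each $\ell_i(\bv_\infty)$ positive at all real places. Then there are vectors $\bv\equiv\bv_0\bmod M_1$, with direction arbitrarily close to that of $\bv_\infty$, such that every prime factor of $\Phi(\bv)$ is split.
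\end{proposition}

\begin{proof}[Deduction of Theorem \ref{t:HW}]
Put $\bv_v=(t_v,1)$ for $v\in S$. Add to $S$ the primes dividing $M$ and those at which $\prod P_i$ is not integral and separable, putting $\bv_p=(1,0)$ at the new primes. If $t_0$ is close to $\infty$ at such a prime, then $t_0-a_i$ has no positive valuation above it. For every $v\in S$, the value of the form $x-a_iy$ at $\bv_v$ is $b_iN_{L_i/K_i}(\zeta_{i,v})$ for some $\zeta_{i,v}\in(L_i\otimes\QQ_v)^*$.

By Dirichlet's theorem in $L_i$ there is $\zeta_i\in L_i^*$, close to $\zeta_{i,p}$ for finite $p\in S$ and with the signs of $\zeta_{i,\infty}$, whose divisor outside $S$ is one prime of absolute degree $1$. Let this prime lie over $\fp_i$ in $K_i$ and over $p_i$ in $\QQ$. We take the $p_i$ distinct and put
\[
\ell_i(x,y)=(x-a_iy)/(b_iN_{L_i/K_i}(\zeta_i)).
\]
Consider the lattice in $\QQ^2$ whose completion is $\ZZ_p\bv_p+p^N\ZZ_p^2$ at $p\in S$, with $N$ large, is $\{(x,y)\in\ZZ_{p_i}^2:\fp_i\mid x-a_iy\}$ at $p_i$, and is $\ZZ_p^2$ elsewhere. The $\ell_i$ are integral on it, and each completion contains a vector at which they are all units. Moreover $\ell_i(\bv_p)$ is close to $1$ for $p\in S$, and $\ell_i(\bv_\infty)$ is positive at the real places.

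Identify this lattice with $\ZZ^2$ and apply Proposition \ref{p:main}, with $\bv_0$ close to the $\bv_p$ and $M_1$ a high power of $\prod_{p\in S}p$. We obtain $(x,y)$ and put $t_0=x/y$. A prime $\fp$ outside $S$ at which $t_0-a_i$ has positive valuation divides $x-a_iy$. So it equals $\fp_i$ or lies over a split prime, as required.
\end{proof}

It remains to prove Proposition \ref{p:main}. By the Chinese remainder theorem we may enlarge $M_1$, changing $\bv_0$. We assume that $M_1$ is divisible by the discriminant of $\Phi$ and by all primes below a large constant, and that $M_1\fo_{K_i}\subset\ell_i(\ZZ^2)$. For $i=1,2$ we let $K_i$ act on $\QQ^2$ by $\ell_i(\alpha\bv)=\alpha\ell_i(\bv)$. An integer $\alpha\equiv1\bmod M_1^2$ of $K_i$ then acts by an integer matrix congruent to the identity modulo $M_1$.

\subsection{The graph}
Let $\ve>0$ be small and fixed, and let $X\to\infty$ along a sequence chosen in \S\ref{s:lin}. Put
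\[
k=2\lceil(\log\log X)^4\rceil,\quad P=(\log X)^{1/\ve^2},\quad A=P^{3k},\quad J=\Big\lfloor\frac{(1-\ve)\log X}{k\log P}\Big\rfloor .
\]
Thus $A=X^{o(1)}$, $k^k=A^{o(1)}$, $J=P^{\ve^2+o(1)}$ and $J^{kJ}\le X^{\ve^2}$.

Let $P\le N\le X$. By Mitsui's prime number theorem \cite{Mi} there are at least $N(\log N)^{-O(1)}$ elements $\zeta\equiv1\bmod M_1^2$ of $\fo_L$ which have prime norm and whose conjugates are all $(1+O(k^{-2}))N^{1/[L:\QQ]}$. Each norm arises $O(1)$ times. Let $\cP(N)$ be the set of these norms, which are split primes. For $p\in\cP(N)$ fix one such $\zeta$ and put $\pi_i(p)=N_{L/K_i}(\zeta)$ for $i=1,2$.

Let $\cP_0=\cP(P^{2k})$, and divide $\cP(P)$ into nearly equal parts $\cP_1,\dots,\cP_k$. Then
\[
\#\cP_0\ge P^{2k}k^{-O(1)},\qquad \#\cP_t\ge Pk^{-O(1)},\qquad \Pi:=\prod_{t=1}^k(\#\cP_t)^J=X^{1-\ve+o(1)}.
\]
A \emph{label} is an integer $a=a_0a_1\cdots a_k$ with $a_t\in\cP_t$. We put $\alpha_i(a)=\prod_t\pi_i(a_t)$. This matrix has determinant $a$ and equals $\sqrt A\,(1+O(1/k))$.

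A \emph{base vertex} is a pair $(\be,p_0)$ with $\be\in\ZZ^2$ primitive, $|\be|\le2A^{19/2}$ and $p_0\in\cP_0$. We take two copies of this set, called sides $1$ and $2$. A \emph{base edge} consists of coprime labels $a,b$ and a primitive vector $\bxi$ with $|\bxi|\le A^{10}$ such that
\[
\bxi=\alpha_1(a)\be_1=\alpha_2(b)\be_2,\qquad \be_1,\be_2\in\ZZ^2 .
\]
It joins $(\be_1,b_0)$ on side $1$ to $(\be_2,a_0)$ on side $2$. A prime factor of $a$ divides $\Phi_1(\bxi)$ and hence no other $\Phi_i(\bxi)$, and likewise for $b$. In particular $\Phi(\bxi)\ne0$.

A \emph{register} is a pair $(t,j)$ with $1\le t\le k$ and $1\le j\le J$. A \emph{state} $s$ is a base vertex $(\be,p_0)$ together with a prime $p_{t,j}\in\cP_t$ in each register. We write
\[
y(s)=p_0\prod_{t,j}p_{t,j}=X^{1-\ve+o(1)}.
\]
An \emph{edge} $E$ consists of a base edge, one \emph{used} register $(t,j_t)$ for each $t$, and a prime from $\cP_t$ in each remaining register $(t,j)$. If $y_E$ is the product of these last primes, we require that $aby_E$ is square-free and that $(y_E,\Phi(\bxi))=1$. The edge joins the state $s_1$ on side $1$ which has the $b_t$ in the used registers to the state $s_2$ on side $2$ which has the $a_t$ there. A step from $s_1$ to $s_2$ \emph{removes} $b_1,\dots,b_k$, \emph{inserts} $a_1,\dots,a_k$, and has matrix $g=\alpha_2(b)^{-1}\alpha_1(a)$. The reverse step does the opposite and has matrix $g^{-1}$.

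For each $\be$ fix $\be^*\in\ZZ^2$ with $\det(\be,\be^*)=1$ and $|\be^*|\ll|\be|$. Attach to $s$ the lattice
\[
\cL_s=\{\bu\in\ZZ^2:y(s)\mid\det(\be,\bu)\}=\{x\be+zy(s)\be^*:x,z\in\ZZ\}.
\]
The lattices $\alpha_1(a)\cL_{s_1}$ and $\alpha_2(b)\cL_{s_2}$ both contain $\bxi$ and have index $aby_E$. Hence they are equal, and we call this lattice $\cL_E$. In coordinates, the bijection $g:\cL_{s_1}\to\cL_{s_2}$ is
\begin{equation}\label{e:shear}
(x,z)\longmapsto(x+cy_Ez,\,z),
\end{equation}
where the integer $c\ll A^{O(1)}$ depends only on the base edge.

\subsection{The counting function}
For functions $f_1,f_2$ on $\ZZ^2$ and a weight $W$, define
\[
\fB_W(f_1,f_2)=\EE_E\,\frac{\sqrt{y(s_1)y(s_2)}}{X^2}\sum_{\bv\in\cL_E}W(E,\bv)f_1(\bu_1)f_2(\bu_2),
\]
where $E$ is a uniformly random edge and $\bv=\alpha_1(a)\bu_1=\alpha_2(b)\bu_2$. We call $f_i$ \emph{admissible} if it is supported on $0<|\bu|\ll X$ and $f_i(\bu)\ll(\tau(\Phi_i(\bu))\log X)^{O(1)}$, where $\tau$ is the divisor function.

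\begin{lemma}\label{l:div}
Let $E$ be an edge and let $\Psi$ be one of $\Phi_1(\bu_1)$, $\Phi_2(\bu_2)$ or $\ell_j(\bv)$ with $j\ge3$. For fixed $C$, the mean of $\tau(\Psi)^C\1_{\Psi\ne0}$ over $\bv\in\cL_E$ with $|\bv|\le C\sqrt AX$ is at most $(\log X)^{O(1)}$.
\end{lemma}

\begin{proof}
By \cite{La} we have $\tau(\Psi)^C\ll\sum\tau(d)^{O(1)}$, summed over $d\mid\Psi$ with $d\le X^{\ve/4}$. The coordinates $(x,z)$ are equidistributed modulo such $d$. The lattice in which $\bu_i$ or $\bv$ varies has square-free index, and at primes dividing this index the leading coefficient of $\Psi$ in $x$ is a unit. So the density of $p^\nu\mid\Psi$ is $O(\min\{p^{-1},\nu p^{1-\nu}\})$. Summing over $d$ gives the result.
\end{proof}

Let $\Omega$ be a small disc around $\bv_\infty$ on which $\ell_3,\dots,\ell_n$ are positive. Put $B_j=X^{c_j}$ for $j=1,2,3$, with constants $c_j$ fixed in \S\ref{s:quad}, and let $X_0=X/(B_1B_2B_3)$. Divide each $\cP(B_j^2)$ into two halves, and let $\cB_{i,j}$ be the image of the $i$th half under $\pi_i$. Put $\cB_i=\cB_{i,1}\cB_{i,2}\cB_{i,3}$.

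Let $\omega_i\ge0$ be a smooth bump function on $L\otimes\RR$, with very small support, around a point of relative norm $\ell_i(\bv_\infty)$. For $u\in K_i$ put
\[
r_i(u)=\sum_{N_{L/K_i}(\zeta)=u}\omega_i\big(\zeta X_0^{-1/[L:K_i]}\big),\qquad F_i(\bu)=\sum_{\rho\in\cB_i}r_i(\ell_i(\bu)/\rho),
\]
where $\zeta$ runs over the elements of $\fo_L$ whose absolute norm has only split prime factors. For the linear forms we use
\[
\lambda(l)=[L(\mu_M):\QQ(\mu_M)]\Big(\sum_p\frac1p\Big)^{-1}\sum_{pp'=l}\log p',
\]
where $p,p'$ are split primes congruent to $1$ modulo $M$ and $X^{1/3}<p\le2X^{1/3}$. Finally, let
\begin{equation}\label{e:N}
\cN=\fB_W(F_1,F_2),\qquad W(E,\bv)=\1_{\bv\equiv\bv_0\bmod M_1}\prod_{j\ge3}\lambda(\ell_j(\bv)).
\end{equation}
A vector counted by $\cN$ lies in $\sqrt AX\Omega$, and all prime factors of $\Phi(\bv)$ are split. So it suffices to prove that $\cN>0$.

\section{Approximating functions}\label{s:4}

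\subsection{The quadratic forms}\label{s:quad}
Fix $i\in\{1,2\}$, drop it from the notation, and write $d_L=[L:K]$. Let $\zeta$ be uniformly distributed in $\fo_L\otimes\ZZ_p$ if $p$ is split, and in its unit group otherwise. Let $\sigma_p$ be the density of $N_{L/K}(\zeta)$ in $\fo_K\otimes\ZZ_p$. For split $p$ we have
\begin{equation}\label{e:sigma}
\sigma_p(u)=\prod_{\fp\mid p}\Big(1-\frac1p\Big)^{d_L-1}\binom{v_\fp(u)+d_L-1}{d_L-1}.
\end{equation}
Otherwise $\sigma_p$ is the normalised indicator of an open group of units, which is the full unit group if $p$ is unramified.

Let $\sigma_{p,\nu}$ be the average of $\sigma_p$ over residue classes modulo $p^\nu$. Put $\chi_{p^\nu}=\sigma_{p,\nu}-\sigma_{p,\nu-1}$ and extend $\chi_q$ multiplicatively in $q$. For ramified $p$ we have $\chi_{p^\nu}=0$ for large $\nu$. For the other primes,
\begin{equation}\label{e:chi}
\begin{gathered}
\chi_{p^\nu}\ll\nu^{O(1)},\qquad \chi_p(u)\ll1/p\ \text{ if $u$ is a unit},\\
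\chi_{p^\nu}(u)=0\ \text{ unless $\fp^{\nu-1}\mid u$ for some $\fp\mid p$}.
\end{gathered}
\end{equation}

Let $Q=X^{c_4}$, with $c_4>0$ small in terms of $L$. Let $\sigma_\infty$ be the density of the push-forward of $\omega(\zeta)\,d\zeta$ under the norm, multiplied by the natural density of the $\zeta$ allowed in $r$. Here $\fo_L$ and $\fo_K$ are given covolume $1$. The function $\sigma_\infty$ is smooth, non-negative, supported near $\ell(\bv_\infty)$ and positive there. For $u\in\fo_K$ put
\[
\hat r(u)=\sigma_\infty(u/X_0)\sum_{q\le Q}\chi_q(u),
\]
and define $\hat F$ from $\hat r$ as $F$ was defined from $r$. Both $F$ and $\hat F$ are admissible, the latter by \eqref{e:chi}.

\begin{lemma}\label{l:four}
There is $c>0$ such that the Fourier transform of $F-\hat F$ on $\ZZ^2$ is $O(X^2Q^{-c})$.
\end{lemma}

\begin{proof}
It suffices to show that $\sum_u(r-\hat r)(u)e(\theta\cdot u)\ll X_0^2Q^{-c}$ for $\theta\in(\RR/\ZZ)^2$. Detect the condition on $\zeta$ by M\"obius inversion over square-free ideals $\mathfrak d\mid\zeta$ composed of primes above non-split primes. Since $L$ is Galois, all but finitely many such primes have degree at least $2$. So the terms with $N\mathfrak d>T$ contribute $O(X_0^2T^{-1/3})$.

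Suppose that $\theta$ is within $Q/X_0$ of a point of order $q\le Q$. Take $T=Q$, divide the $\zeta$ into classes modulo $qN\mathfrak d$, and replace sums by integrals. With error $O(X_0^2Q^{-1/3})$, this gives the term that Poisson summation gives for $\hat r$.

For other $\theta$, Poisson summation bounds the sum for $\hat r$ by $O(X_0^2/Q)$. For $r$ we take $T$ to be a small power of $Q$ and apply Weyl's inequality in each class modulo $N\mathfrak d$. This saves a power of $Q$, because the two coordinates of $N_{L/K}(\zeta)$ are linearly independent forms.
\end{proof}

We need a stronger bound, in which the frequency may change from line to line. Fix $c_3$ small in terms of $c_4$, then $c_2$ small in terms of $c_3$, then $c_1$ small in terms of $c_2$, and finally $c_0>0$ small in terms of $c_1$. The constant $\ve$ will be small in terms of $c_0$.

\begin{lemma}\label{l:hor}
For $f=F-\hat F$ and every primitive $\be$ with $|\be|\le A^{10}$ we have
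\begin{equation}\label{e:hor}
\sum_{y\in\ZZ}\sup_\theta\Big|\sum_{x\in\ZZ}f(x\be+y\be^*)e(\theta x)\Big|^2\le X^{3-c_0}.
\end{equation}
\end{lemma}

\begin{proof}
In this proof $\lesssim$ and $\gtrsim$ hide factors $X^{o(1)}$. Write $K=\QQ(\vartheta)$ with $\vartheta^2=D$ square-free. Embed $\ZZ^2$ in $\ZZ[\vartheta]$ by $\bu\mapsto2\ell(\bu)\overline{\ell(\be)}$ and extend $f$ by zero. The lines in \eqref{e:hor} become lines $\ZZ+y\vartheta$. For each $j$, the function $f$ is the multiplicative convolution of the indicator of $\cB_{i,j}$ with a function of size $\lesssim1$, supported on elements with coordinates $\lesssim X/B_j$.

\smallskip\noindent\emph{A Type II inequality.}
Let $G(x+y\vartheta)=g(y)e(\theta(y)x)$ with $|g|\le1$. Suppose that $|\sum fG|\ge\eta X^2$, where $B^{-1/100}\le\eta\le X^{-c_0}$ and $B=B_j$. Divide $\cB_{i,j}$ along segments of length $\eta^{-3}$ parallel to $\ZZ$ and apply Cauchy's inequality. The diagonal is negligible. We find non-zero integers $d\ll\eta^{-3}$ and $l\ll B$, and a set $\mathcal M$ of $\gtrsim\eta^2B$ integers $m\ll B$, such that
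\[
\Big|\sum_\alpha G(\alpha\rho)\overline{G(\alpha\rho')}\Big|\gtrsim\eta^2X^2/B^2,\qquad \rho=m+l\vartheta,\quad\rho'=\rho+d .
\]
Here $\alpha$ runs over a box of side $X^{1+o(1)}/B$. Let $H=\eta^3X/B^2$. Replace $\alpha$ by $\alpha+h\bar\rho+h'\bar\rho'$, average over $1\le h,h'\le H$, and then fix $\alpha$. The $\vartheta$-coordinate of $\rho\bar\rho'$ is $dl$. So for each $m\in\mathcal M$ there are integers $y_1,y_2$ with
\begin{equation}\label{e:II}
\Big|\sum_{h,h'}u(h)u'(h')e\big(N(\rho)h\,\theta(y_1+dlh')-N(\rho')h'\,\theta(y_2-dlh)\big)\Big|\gtrsim\eta^2H^2 .
\end{equation}
Here $u'(h')$ and $u(h)$ are $g(y_1+dlh')$ and $\overline{g(y_2-dlh)}$ multiplied by phases, which are linear if $\theta$ is constant.

Suppose now that \eqref{e:hor} fails, and let $\delta=X^{-c_0}$ and $N=\lceil X/\delta\rceil$. There is a set $\mathcal Y$ of $\gtrsim\delta X$ integers $y$, and there are $\theta(y)\in N^{-1}\ZZ/\ZZ$, with $|\sum_xf(x+y\vartheta)e(\theta(y)x)|\ge\delta X$. Any subset $\mathcal Y'\subset\mathcal Y$ thus supports a function $g$ with $\sum fG\ge\delta X\#\mathcal Y'$.

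\smallskip\noindent\emph{Step 1: the graph of $\theta$ has additive structure.}
Apply \eqref{e:II} with $j=1$ and $\eta=\delta^3$. Place the weights $u'(h')$ at the points $(h',N\theta(y_1+dlh'))$ of $(\ZZ/N\ZZ)^2$. By \eqref{e:II}, the resulting function has $\gtrsim\eta^2H$ distinct Fourier coefficients of size $\gtrsim\eta^2H$. Taking fourth moments, the graph of $\theta$ has at least $X^3B_1^{-O(1)}$ additive quadruples. We apply the Balog--Szemer\'edi--Gowers theorem and Pl\"unnecke's inequality \cite{TV}. They give $\kappa=B_1^{O(1)}$ and a part $\Gamma$ of the graph with $\#\Gamma\ge X/\kappa$ and $\#(3\Gamma-2\Gamma)\le\kappa\#\Gamma$. Since $\Gamma$ is a graph, at most $\kappa$ elements of $2\Gamma-2\Gamma$ have a given first coordinate.

\smallskip\noindent\emph{Step 2: $\theta$ is often constant.}
Apply \eqref{e:II} with $j=2$ and $\eta=\delta/\kappa$, taking $g$ supported on the projection of $\Gamma$. For $\nu=1,2$ let
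\[
\cA_\nu=\{(h,\phi):|h|\le\nu H,\ (dlh,\phi)\in\nu\Gamma-\nu\Gamma\},
\]
so that $\#\cA_2\ll\kappa H$. Define a bi-additive pairing by
\[
\psi_m\big((h,\phi),(h',\phi')\big)=N(\rho)h\phi'+N(\rho')h'\phi .
\]
Measure $h$, $h'$ and the values of $\theta$ from fixed points in the supports of $u$ and $u'$. Then \eqref{e:II} says that
\[
S=\sum_{a,a'}u(a)u'(a')e(\psi_m(a,a'))
\]
has modulus $\gtrsim\eta^2H^2$, for new $1$-bounded functions $u,u'$ supported on $\cA_1$. For any $a,a'\in\cA_1$, a change of variables gives
\[
Se(-\psi_m(a,a'))=\sum_{t,t'\in\cA_2}e(\psi_m(t,t'))\cdot u(a-t)e(-\psi_m(a,t'))\cdot u'(a'-t')e(-\psi_m(t,a')).
\]
So on $\cA_1\times\cA_1$, each function $e(\pm\psi_m)$ is a linear combination of products of two $1$-bounded functions of one variable, with coefficients of total modulus $\kappa^{O(1)}$. This property passes to products of boundedly many such functions.

By Cauchy's inequality, $\sum_{\nu\le3}(m_\nu+d)^2=\sum_{\nu\ge4}(m_\nu+d)^2$ has $\gtrsim\eta^{12}B_2^4$ solutions in $\mathcal M^6$. Only $\lesssim B_2^3$ of them also satisfy $m_1+m_2+m_3=m_4+m_5+m_6$. Take any other solution and form the corresponding signed sum of the $\psi_{m_\nu}$. The terms in $N(\rho')$ cancel, and we are left with $ch\phi'$ for an integer $0<|c|\ll B_2^2$. Thus $e(ch\phi')$ has the property above.

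There are $\gtrsim\eta^2H$ first coordinates $h$ in $\cA_1$. Suppose that $\cA_1$ has $T$ second coordinates $\phi'$ for which the $c\phi'$ are $1/H$-separated. The matrix $(e(ch\phi'))$ then has operator norm $O(\sqrt H)$, by the large sieve. Pairing it with its own decomposition into products gives $T\le\kappa^{O(1)}$. Hence $\cA_1$ has only $B_2^{O(1)}$ second coordinates. It follows that $\theta(y)$ takes a single value $\theta_0$ for at least $XB_2^{-O(1)}$ elements of $\mathcal Y$.

\smallskip\noindent\emph{Step 3: a large Fourier coefficient.}
Take $\theta=\theta_0$ constant, and let $g(y)$ be the conjugate of $\sum_xf(x+y\vartheta)e(\theta_0x)$ divided by $X^{1+o(1)}$. Then $\sum fG\ge X^2B_2^{-O(1)}$, and \eqref{e:II} applies with $j=3$. It shows that $g$, twisted by a linear phase, has a sum of modulus $\gtrsim\eta^2H$ over a progression. By completion $g$ has a Fourier coefficient of this size. So $f$ has one of size at least $X^2B_3^{-3}$, contrary to Lemma \ref{l:four}.
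\end{proof}

\subsection{The linear forms}\label{s:lin}
Let $X_1=AX$ and $R=\exp((\log X)^{1/10})$. For large $w$ define
\[
\Lambda_w(l)=\frac{M}{\phi(M)}\1_{l\equiv1\bmod M}\prod_{p\le w,\ p\nmid M}\frac{p}{p-1}\1_{p\nmid l}.
\]

We choose $X$ so as to avoid exceptional zeros, by the device of Maier \cite{Mai}. Consider the Hecke $L$-functions of $L(\mu_M)$ obtained by composing the norm with Dirichlet characters of modulus at most $R^2$. For some $c>0$ they have between them at most one zero with $\Re s>1-c/\log(R(1+|\Im s|))$, and it is real \cite[\S1]{We}. If there is such a zero $\beta$ with $1-\beta<c/(2\log R)$, we increase $R$ until equality holds. Thus there are arbitrarily large $R$ for which the region with $c/2$ in place of $c$ has no zeros. We use only the corresponding $X$. The prime number theorem for these $L$-functions and the fundamental lemma of the sieve \cite[Ch.~5 and 6]{IK} then give
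\begin{equation}\label{e:SW}
\sum_{l\in I}(\lambda-\Lambda_R)(l)\ll X_1/R
\end{equation}
for every progression $I\subset[1,X_1]$ of difference at most $R$.

The next lemma adapts Leng's treatment of the von Mangoldt function \cite[\S5]{Le}. See \cite{FKT} for qualitative results on primes in Chebotarev classes.

\begin{lemma}\label{l:gow}
For fixed $s$ and $C$ we have $\|\lambda-\Lambda_R\|_{U^s[X_1]}\ll A^{-C}$.
\end{lemma}

\begin{proof}
Call a quantity \emph{moderate} if it is at most $\exp((\log\log X)^{O(1)})$, and call a mean value \emph{large} if its reciprocal is moderate. All nilsequences $F(g(\cdot)\Gamma)$ below have bounded degree, dimension $(\log\log X)^{O(1)}$, and moderate complexity and Lipschitz norm. We use two results.

(a) A $1$-bounded function with large $U^s$ norm has large correlation with such a nilsequence \cite{LSS}.

(b) Let $G$ have step $t$, and let $F$ have a non-zero moderate frequency $\xi$ on the last term $G_{(t)}$ of the lower central series. Suppose that $F(g(\cdot)\Gamma)$ has large mean on a box in $O(1)$ variables whose sides exceed a suitable moderate bound. Then there are horizontal characters $\eta$ of moderate size, with moderate smoothness norms $\|\eta\circ g\|_{C^\infty}$ on the box, whose common kernel $G'$ satisfies $\xi(G'_{(t)})=0$. This is the main theorem of \cite{Le}.

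On $[1,X_1]$ we have $\lambda,\Lambda_R\ll(\log X)^2$. By (a), it suffices to show that $(\lambda-\Lambda_R)\1_I$ has no large correlation with a nilsequence, for any progression $I\subset[1,X_1]$. Only progressions of moderate difference matter. We use induction on the step $t$, the case $t=0$ being \eqref{e:SW}. By Fourier expansion we may assume that $F$ has a moderate frequency $\xi$ on $G_{(t)}$. If $\xi=0$ we pass to $G/G_{(t)}$, so suppose that $\xi\neq0$.

One of $\lambda\1_I$ and $\Lambda_R\1_I$ has large correlation. By the fundamental lemma, $\Lambda_R$ may be replaced by a sieve weight of level $X^{1/3}$. In either case, after absorbing the condition modulo $M$ into $I$, there is $D\le2X^{1/3}$ such that
\[
X_1^{-1}\sum_{D\le d<2D}\ \sum_{dl\in I}\alpha(d)\beta(l)F(g(dl)\Gamma)
\]
is large. Here $\alpha,\beta$ are $1$-bounded, and $\beta=1$ unless $D\gg X^{1/3}$.

Suppose that $D$ exceeds a suitable moderate bound. Remove the condition $dl\in I$ by dividing $d$ and $l$ into residue classes and short intervals. Two applications of Cauchy's inequality show that $F\otimes\bar F\otimes\bar F\otimes F$ has large mean along $(g(dl),g(dl'),g(d'l),g(d'l'))$, for $d,d'\le2D$ and $l,l'\le X_1/D$. Apply (b) to $G^4$, and let $\eta$ run over the first components of the resulting characters. Their common kernel $G'$ has $\xi(G'_{(t)})=0$. Inspecting the coefficients of the monomials $d^jl^j$, we see that $\|\eta\circ g\|_{C^\infty[X_1]}$ is moderate once $\eta$ is multiplied by a bounded integer.

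If $D$ is below that bound, we fix $d$ and apply (b) on the progression traced by $dl$. Its length is $X_1$ divided by a moderate quantity. So we reach the same conclusion after multiplying each $\eta$ by a moderate integer.

The factorisation lemma (\cite[Prop.~9.2]{GT}, with the bounds of \cite{Le}) now gives $g=\epsilon g'\gamma$. Here $g'$ takes values in $G'$, the sequence $\epsilon$ is smooth on $[1,X_1]$, and $\gamma$ is rational and periodic modulo $\Gamma$, all with moderate parameters. Divide $I$ into moderately many progressions on which $\gamma\Gamma$ is constant and $\epsilon$ is almost constant. On one of them we get a large correlation with a nilsequence on a rational conjugate of $G'$. Since $\xi(G'_{(t)})=0$, it descends to a group of step less than $t$, contrary to the induction hypothesis.
\end{proof}

For a real function $f$ and finite multisets $H_j\subset\ZZ$, write
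\[
\square(f;H_1,\dots,H_s)(l)=\EE_{h_j^{(0)},h_j^{(1)}\in H_j}\prod_{\iota\in\{0,1\}^s}f\big(l+h_1^{(\iota_1)}+\dots+h_s^{(\iota_s)}\big)\ \ge0 .
\]
We use the iterated concatenation theorem of Kravitz, Kuca and Leng \cite[\S6]{KKL}; see also \cite{GS}. It states the following. Let $q$ be a power of $2$, let $f$ be $1$-bounded and supported on $[1,N]$, and let $H_{j,i}\subset[-N,N]$ be symmetric sets, with $i$ in a finite index set. If $\EE_i\sum_l\square(f;H_{1,i},\dots,H_{s,i})(l)\ge\delta N$, then for some $t=O_{s,q}(1)$,
\begin{equation}\label{e:KKL}
\EE_{i_1,\dots,i_t}\sum_l\square\big(f;(H_{j,i_{k_1}}+\dots+H_{j,i_{k_q}})_{j\le s,\ k_1<\dots<k_q\le t}\big)(l)\gg\delta^{O_{s,q}(1)}N .
\end{equation}

\begin{lemma}\label{l:conc}
Fix $s,C,C'$, integers $0<|d_j|\le A^C$ and a set of $O(k)$ registers. Fill the other registers independently and uniformly, and let $y$ be the product of their primes. Put $H_{j,y}=\{d_jyt:|t|\le X/(yA^C)\}$. Then
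\[
\EE_y\sum_l\square\big((\lambda-\Lambda_R)\1_{[1,X_1]};H_{1,y},\dots,H_{s,y}\big)(l)\ll XA^{-C'}.
\]
\end{lemma}

\begin{proof}
Let $\Theta(\theta)=\EE_y|\EE_te(\theta yt)|^2$. We have $y\le y_+=X^{1-\ve+o(1)}$, and each value of $y$ has probability at most $X^{\ve^2+o(1)}/y_+$. Hence $\Theta(\theta)\ll X^{-\ve^2}$ unless $\|\theta y\|\le X^{-\ve/2}$ for at least $y_+X^{-3\ve^2}$ integers $y\le y_+$. In that case Vinogradov's lemma \cite[Lemma 3.2]{GT} gives $\theta=a/r+\beta$, with $(a,r)=1$, $r\le X^{O(\ve^2)}$ and $|\beta|y_+\le1/(2r)$. The $y$ not divisible by $r$ then contribute $O(X^{-\ve})$. Also $\Pr(r\mid y)\le r^{-1/2}$. So
\[
\Theta(\theta)\ll X^{-\ve^2}+r^{-1/2}\min\{1,A^C/(X|\beta|)\}.
\]
It follows that $\int_0^1\Theta^q\ll A^C/X$ for a power of two $q\ge\ve^{-2}$. This integral is the expected collision probability of each multiset in \eqref{e:KKL}.

If the lemma fails, then the left side of \eqref{e:KKL} is at least $XA^{-O(1)}$. By Markov's inequality there is a choice of indices for which the sum over $l$ is of this size and all the multisets, say $s'$ in number, have collision probability at most $A^{O(1)}/X$. Each difference $h_j^{(1)}-h_j^{(0)}$ then takes any given value with probability at most $A^{O(1)}/X$. One application of Cauchy's inequality gives $\|\lambda-\Lambda_R\|_{U^{s'+1}[X_1]}\ge A^{-O(1)}$, contrary to Lemma \ref{l:gow}.
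\end{proof}

\section{The random walk}\label{s:5}

\subsection{Single steps}
For coprime labels $a,b$ there are $\asymp A^{18}$ choices of $\bxi$. Choose $a$, $b$, the used registers and the remaining primes independently and uniformly, and then choose $\bxi$. The conditions on an edge hold with probability $1-o(1)$. So the uniform measure on edges is at most a constant multiple of this measure. Each side has $S_0\asymp A^{19}\Pi\,\#\cP_0$ states, and the number of edges is
\begin{equation}\label{e:edges}
E_0=S_0J^kA^{o(1)}.
\end{equation}

For labels $a,a'$ define the integer
\[
\Delta(a,a')=\big(\alpha_1(a)\overline{\alpha_1(a')}-\overline{\alpha_1(a)}\alpha_1(a')\big)/\sqrt{\operatorname{disc}K_1}\ll A/k .
\]
It vanishes only if $a=a'$. Suppose that two base edges have the same $\be_1$, and that a prime $p$ divides both $b$ and $b'$. Then $\alpha_1(a')\alpha_1(a)^{-1}$ preserves a zero of $\Phi_2$ in $\PP^1(\mathbb F_p)$. A non-scalar element of $(\fo_{K_1}/p)^*$ preserves only the zeros of $\Phi_1$. Therefore
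\begin{equation}\label{e:Delta}
p\mid\Delta(a,a').
\end{equation}

\begin{lemma}\label{l:step}
A base edge leaving a given base vertex is determined by the $k$ primes it removes. It is determined up to $2^{O(k)}$ choices by the $k$ primes it inserts.
\end{lemma}

\begin{proof}
By symmetry we start on side $1$, so $b_0$ is known. If $b$ is known, then two choices $a,a'$ satisfy $b\mid\Delta(a,a')$, so $a=a'$. If $a_1,\dots,a_k$ are known, then two choices satisfy $b_0\mid\Delta(a,a')/(a_1\cdots a_k)$. This quotient is $o(b_0)$, so again $a=a'$. Then $\bxi$ is known, and $b$ divides $\Phi_2(\bxi)$, which has $O(k)$ prime factors exceeding $P/2$.
\end{proof}

Thus every state has degree at most $J^k$. By \eqref{e:edges}, it is an end of a random edge with probability at most $1/\Pi$. The next lemma says that the edges at a typical state are spread over the registers.

\begin{lemma}\label{l:spread}
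For each state $s$ let $T_s$ be a set of at least $\ve kJ$ registers, and let $i\in\{1,2\}$. The probability that a random edge uses fewer than $\ve k/4$ registers of $T_{s_i}$ is at most $e^{-\ve k/40}$.
\end{lemma}

\begin{proof}
Take $i=1$. Let $I$ be either half of $\{1,\dots,k\}$, and put $\mathbf j=(j_t)_{t\in I}$. We claim that two independent edges have the same $(s_1,\mathbf j)$ with probability at most $k^{O(1)}J^{-k/2}/S_0$.

Let $I'$ be the set of $t\notin I$ for which $j_t=j'_t$. If the states agree, then $b_t=b'_t$ exactly when $t\in\{0\}\cup I\cup I'$. Let $b_*$ be the product of these primes. The common vector $\be_1$ lies in a lattice of index $bb'/b_*$, and $b_*\mid\Delta(a,a')$ by \eqref{e:Delta}. Given the labels, the vectors $\be_1$ therefore agree with probability $O(A^{-19}b_*)$. So the probability in question is
\[
\ll\frac{J^{-k/2}}{S_0}\sum_{I'}J^{-\#I'}\,\EE\big[b_*\1_{b_*\mid\Delta(a,a')}\1_{(b_*,aa')=1}\big].
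\]
The terms with $a=a'$ contribute at most $A^{-1+o(1)}P^{5k/2}(1+P/J)^{k/2}=o(1)$ to the sum. If $a\ne a'$, then $\Delta(a,a')$ has $O(k)$ prime factors exceeding $P/2$. Averaging over $b_t$ for $t\in\{0\}\cup I'$ thus gives a factor $k^{O(1+\#I')}$. It remains to treat $b_I=\prod_{t\in I}b_t\ll P^{k/2}$. When everything but $a_0$ is fixed, the condition $b_I\mid\Delta(a,a')$ puts $\pi_1(a_0)$ in a lattice of index $b_I$. Since $\pi_1(a_0)$ has size $P^k$, this has probability at most $k^{O(1)}/b_I$. The sum is therefore at most $k^{O(1)}(1+k^{O(1)}/J)^k$, which proves the claim.

For each $s$, one half $I$ accounts for at least $\ve kJ/2$ registers of $T_s$. By Chernoff's inequality, the proportion of $\mathbf j$ meeting fewer than $\ve k/4$ of them is at most $e^{-\ve k/16}$. By the claim and Cauchy's inequality, these pairs $(s,\mathbf j)$ have probability at most $k^{O(1)}e^{-\ve k/32}$.
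\end{proof}

\subsection{Counting walks}
Let $m_2$ be an even integer, large in terms of $\ve$. Let $m_1$ be an even integer, large in terms of $m_2$, and put $m=m_1+m_2$. All walks have length at most $2m$.

We write $u\preceq v$ if $u\le A^Cv$ for large $X$, where $C$ may depend on $\ve$ but \emph{not on $m_1$ or $m_2$}. The constants in $O_\ve(\cdot)$ obey the same rule. Factors $k^{O(km)}=A^{o(1)}$ are harmless in this notation, and so is the choice of a single base vertex or base edge.

List in order the primes removed and inserted along a walk. A \emph{repetition} is an entry equal to an earlier one. The primes in a state on a walk are distinct. So a removed prime is a repetition exactly when its register has been used before. For the same reason, a walk is determined by its first state and its base edges.

\begin{lemma}\label{l:rep}
The number of walks of length $\mu$ with at least $r$ repetitions is $\preceq\Pi J^{k\mu-r/2}$.
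\end{lemma}

\begin{proof}
Fix the first base vertex and the places of the repetitions in the list. Consider a step at which $u$ removed primes and $u'$ inserted primes are repetitions. There are at most $J^{k-u}A^{o(1)}$ choices for its registers. By Lemma \ref{l:step} there are at most $P^{k-\max(u,u')}A^{o(1)}$ choices for its base edge. The step uses $k-u$ new registers, which divides the number of ways to fill the unused registers by $P^{k-u}A^{o(1)}$. Its net contribution is at most $J^{k-\max(u,u')}A^{o(1)}$, and the lemma follows.
\end{proof}

We say that an inserted prime is \emph{predicted} if it lies in a set of size $k^{O(1)}$ determined by the earlier steps and by data fixed in advance. By Lemma \ref{l:step}, there are $\preceq1$ sequences of base edges in which all but $O_\ve(k)$ inserted primes are predicted.

\begin{lemma}\label{l:rigid}
Let $\fl,\fl'\subset\QQ^2$ be lines, one of which has height $A^{O_m(1)}$. Consider walks with $O_\ve(k)$ repetitions whose first base vector is not in $\fl$ and whose matrix $g=g_\mu\cdots g_1$ maps $\fl$ to $\fl'$. There are $\preceq1$ possibilities for their sequence of base edges.
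\end{lemma}

\begin{proof}
Let $\bw,\bw'$ be primitive vectors on $\fl,\fl'$. If such a walk exists, both have size $A^{O_m(1)}$. Fix the last base vector $\be'$, which is not in $\fl'$. Let $p$ be inserted at step $t$ and occur only once in the list. Then $g_t$ is integral at $p$ and has rank $1$ modulo $p$, while the other steps are invertible at $p$. So the image of $g$ modulo $p$ is spanned by $\be'$. If $g\bw\not\equiv0\bmod p$, then $p$ divides $\det(\be',\bw')\ne0$. Otherwise $p$ divides the numerator of $\Phi_i(g_{t-1}\cdots g_1\bw)\neq0$, where step $t$ starts on side $i$. In both cases $p$ is predicted.
\end{proof}

\subsection{Pairs of walks}
Let $\gamma=(s_0,\dots,s_m)$ be the stationary simple random walk starting on side $1$. Thus its first edge is uniform, and each later edge is uniform among the edges at the current state. From now on the subscript of a state denotes time.

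Let $U$ be the base edges and used registers of the first $m_1$ steps, and let $V$ be those of the last $m_2$ steps. Put $\cC=(U,s_m)$. Let $\gamma'$ be a conditionally independent copy of $\gamma$ given $\cC$, with first state $s'_0$ and last part $V'$. We write $\varpi=(\gamma,\gamma')$. This pair is determined by its \emph{long walk}, which follows $\gamma$ and then returns along the last $m_2$ steps of $\gamma'$.

Let $g_U,g_V,g_{V'}$ be the matrices of these pieces and put $\eta=g_{V'}^{-1}g_V$. The states $s_0$ and $s'_0$ have the same base vector $\be$. By \eqref{e:shear}, the map $g_U^{-1}\eta g_U:\cL_{s_0}\to\cL_{s'_0}$ is a shear $(x,z)\mapsto(x+Nz,z)$. That is,
\begin{equation}\label{e:Ndef}
g_U^{-1}\eta g_U\big(y(s_0)\be^*\big)=N\be+y(s'_0)\be^* .
\end{equation}
The integer $N=N(\varpi)$ is divisible by the prime in every register that neither walk uses.

Fix a partition of the registers into $\lceil2km_1/\ve\rceil$ nearly equal blocks. Let $\cR$ be the union of the blocks containing a register used by $U$. Then $\#\cR\le\ve kJ$, and there are $A^{o(1)}$ possibilities for $\cR$. Put
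\[
\cZ=(s_0,s'_0,V,V',\cR).
\]

\begin{lemma}\label{l:good}
There is a set of \emph{good} pairs, of probability $1-O(e^{-k})$, with the following properties.
\begin{enumerate}
\item For a good pair, $\gamma$ and the long walk have $O_\ve(k)$ repetitions, and
\[
\Pr(\gamma\mid\cC)\preceq J^{-km_2},\qquad\Pr(\varpi)\preceq J^{-k(m_1+2m_2)}/\Pi,\qquad\Pr(\varpi\mid\cZ)\preceq J^{-km_1}.
\]
\item For given $s_0$, there are $\preceq J^{2km_2}$ values of $\cZ$ arising from good pairs.
\item Given $\cZ$ and lines $\fl\not\ni\be$ and $\fl'$ as in Lemma \ref{l:rigid}, the conditional probability that $\varpi$ is good and $g_U\fl=\fl'$ is at most $A^{-m_2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a state \emph{poor} if its degree is less than $e^{-k}E_0/S_0$. The walk meets a poor state with probability $O(e^{-k})$. Any other walk has probability $\preceq J^{-km}/\Pi$, by \eqref{e:edges}. By Lemma \ref{l:rep}, those with more than $C_\ve k$ repetitions have total probability at most $A^{-1}$, for a suitable $C_\ve$. We discard the pairs in which $\gamma$ or $\gamma'$ is of either kind.

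The remaining walks give $\preceq\Pi J^{km_1}$ values of $\cC$. Indeed, choose $s_m$, the registers of $U$ and the base vertex at time $m_1$. With $O_\ve(k)$ exceptions, the primes inserted by $U$ can be read from $s_m$. Lemma \ref{l:step} then recovers $U$ backwards. So at a cost $A^{-1}$ we may assume that $\Pr(\cC)\succeq J^{-km_1}/\Pi$. This gives the first two bounds in (1). By the second of these and Lemma \ref{l:rep}, we may also assume that the long walk has $O_\ve(k)$ repetitions.

For (2), choose $\cR$, the base vertex at time $m_1$ and the registers of $V$ and $V'$. With $O_\ve(k)$ exceptions, the primes removed in the last $2m_2$ steps of the long walk can be read from $s_0$. So there are $\preceq1$ choices for $V$ and $V'$. These data determine $s'_0$ once we specify which of their registers are also used by $U$. This proves (2). At a further cost $A^{-1}$ we may now assume that $\Pr(\cZ)\succeq J^{-2km_2}/\Pi$, which gives the last bound in (1). Finally, (3) follows from that bound and Lemma \ref{l:rigid}, since $m_1$ is large.
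\end{proof}

Let $\cD$ be the set of registers outside $\cR$ that are used by $V$ or $V'$. Let $D$ be the product of the primes of $s_0$ in these registers. Given $\cZ$, take two independent pairs $\varpi,\tilde\varpi$ and define
\[
\operatorname{col}(\cZ)=D\Pr\big(\varpi,\tilde\varpi\text{ are good and }N(\varpi)\equiv N(\tilde\varpi)\bmod D\ \big|\ \cZ\big).
\]
The key fact is that $N$ is well spread modulo $D$, with a loss independent of $m_2$.

\begin{lemma}\label{l:col}
We have $\EE\operatorname{col}(\cZ)\preceq1$.
\end{lemma}

\begin{proof}
Put $u=g_{\tilde U}g_U^{-1}$. Since $D\le A^{m_2}$, the case $u=1$ contributes at most $1$, by Lemma \ref{l:good}(3). Suppose that $u\ne1$. The matrix $u$ fixes $\be'=g_U\be$, so the vector $\bw=(u-1)\be'^*$ is non-zero. It has height $A^{O_m(1)}$.

Let $p\mid D$ occur only once in the list of the long walk. The matrices $g_U$ and $g_{\tilde U}$ are invertible at $p$, because the register of $p$ is outside $\cR$. The matrix $\eta^{-1}$ is integral at $p$ and has rank $1$ modulo $p$. Its kernel $\kappa$ does not contain $\be'$. We have $p\mid y(s_0)$ and $p\nmid y(s'_0)$, so \eqref{e:Ndef} shows that $g_U^{-1}\kappa$ is spanned by $N\be+y(s'_0)\be^*$. Thus $N(\varpi)\equiv N(\tilde\varpi)\bmod p$ implies that $u\kappa=\kappa$. It follows that $\bw\in\kappa$, that is,
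\begin{equation}\label{e:ker}
\eta^{-1}\bw\equiv0\bmod p .
\end{equation}

We now count the possible $(\varpi,\tilde\varpi)$. Choose the registers of $U,\tilde U,V,V'$, in $J^{2km}$ ways. This fixes $\cR$ and $\cD$. Choose all of $s_0$ apart from the primes in $\cD$, in $\preceq\Pi P^{-\#\cD}$ ways. Since $U$ and $\tilde U$ use only registers in $\cR$, they are now determined, and so is $\bw$.

Traverse the last $2m_2$ steps of the long walk backwards. This walk has matrix $\eta^{-1}$. With $O_\ve(k)$ exceptions, a prime it inserts occurs only once and is the prime of $s_0$ in the register concerned. If that register is outside $\cD$, the prime is known. Otherwise it is predicted by \eqref{e:ker}, as in the proof of Lemma \ref{l:rigid}. So there are $\preceq1$ choices for $V$ and $V'$, and they determine the primes in $\cD$.

By Lemma \ref{l:good}(1), each $(\varpi,\tilde\varpi)$ has probability $\preceq J^{-2km}/\Pi$. Since $D\ll P^{\#\cD}$, the lemma follows.
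\end{proof}

\section{Two bilinear estimates}\label{s:6}

Let $f_1,f_2$ be admissible and let $|W|\le1$. For a state $s$ on side $1$ that lies on some edge, put
\[
f(s;x,z)=y(s)^{1/2}X^{-1}f_1(x\be+zy(s)\be^*).
\]
By Lemma \ref{l:div},
\begin{equation}\label{e:norms}
\sum_{x,z}|f(s;x,z)|^2\le(\log X)^{O(1)},\qquad\sum_{x,z}|f(s;x,z)|^4\le(\log X)^{O(1)}y(s)X^{-2}.
\end{equation}
Use the inner product that averages over states and sums over $(x,z)$. Let $S$ be the operator which transports a function along a random edge by \eqref{e:shear} and multiplies it by $W$. Then $|\fB_W(f_1,f_2)|\le(\log X)^{O(1)}\|Sf\|$. By the spectral theorem,
\[
\|Sf\|^{2m}\le\|f\|^{2m-2}\|(S^*S)^{m/2}f\|^2 .
\]
The function $(S^*S)^{m/2}f$ is a conditional expectation over $\gamma$, given $s_m$. Conditioning on $\cC$ instead can only increase its norm. Hence
\begin{equation}\label{e:I}
|\fB_W(f_1,f_2)|^{2m}\le(\log X)^{O(1)}(|I|+e^{-k}),
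\end{equation}
where
\[
I=\EE_\varpi\sum_{x,z}W_\varpi(x,z)f(s_0;x,z)\overline{f(s'_0;x+Nz,z)} .
\]
For good $\varpi$, the factor $W_\varpi$ is the product of the values of $W$ or $\bar W$ at the $2m$ edges of $\gamma$ and $\gamma'$. For other $\varpi$ it is zero.

\subsection{Weights depending only on the edge}

\begin{proposition}\label{p:B}
Suppose that $W$ depends only on $E$, and that $f_1$ or $f_2$ satisfies \eqref{e:hor} for all base vectors $\be$. Then $\fB_W(f_1,f_2)\ll e^{-ck}$ for some $c>0$.
\end{proposition}

\begin{proof}
By symmetry we may suppose that $f_1$ satisfies \eqref{e:hor}. Put
\[
\tilde f(s;\theta,z)=\sum_xf(s;x,z)e(\theta x),\qquad S_\cZ(\phi)=\EE[W_\varpi e(\phi N)\mid\cZ].
\]
Parseval's identity, Cauchy's inequality and \eqref{e:norms} give
\begin{equation}\label{e:I2}
|I|^2\le(\log X)^{O(1)}\,\EE_{s_0}\sum_z\int_0^1|\tilde f(s_0;\theta,z)|^2\,\EE\big[|S_\cZ(z\theta)|^2\mid s_0\big]\,d\theta .
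\end{equation}
Let $\delta=e^{-\ve k/200}$, and call $\phi\in\RR/\ZZ$ \emph{bad} for $s_0$ if $\EE[|S_\cZ(\phi)|^2\mid s_0]>\delta$. We claim that, outside a set of $s_0$ of probability at most $\delta$, the bad $\phi$ have measure at most $X^{-1+O(\ve)}$. The implied constant here is absolute.

By Lemma \ref{l:col} there is $C_\ve$ such that $\operatorname{col}(\cZ)>A^{C_\ve}$ with probability at most $A^{-1}$. Put
\begin{align*}
\pi(s_0,\cR)={}&\Pr(\operatorname{col}(\cZ)>A^{C_\ve}\mid s_0,\cR)\\
&+\max_T\Pr(\text{some step of $V$ uses fewer than $\ve k/4$ registers of $T$}\mid s_0,\cR),
\end{align*}
where $T$ runs over sets of at least $\ve kJ$ registers. The pair $(s_0,\cR)$ is determined by the walk before $V$. So the Markov property and Lemma \ref{l:spread}, applied with the worst choice of $T_s$ at each state, give $\EE\pi\le\delta^4$. We discard the $s_0$ with $\EE[\pi\mid s_0]>\delta^3$.

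Fix a remaining $s_0$, and let $y_*=X^{1-\ve+o(1)}$ be the product of the primes in its registers. Write
\[
\phi=\phi_\infty+\sum_{p\mid y_*}h_p/p,\qquad0\le\phi_\infty<1/y_*,\quad h_p\in\ZZ/p\ZZ .
\]
We fix $\phi_\infty$ and count the vectors $(h_p)$ for which $\phi$ is bad. For such $\phi$ we have $\Pr(|S_\cZ(\phi)|^2>\delta/2\mid s_0)>\delta/2$. Hence there is $\cR$ with
\begin{equation}\label{e:R}
\Pr(|S_\cZ(\phi)|^2>\delta/2\mid s_0,\cR)>\pi(s_0,\cR).
\end{equation}
We first specify $\cR$ and the $h_p$ in its registers. There are at most $X^{\ve+o(1)}$ ways to do so.

Let $T$ be the set of registers whose $h_p$ is still unspecified, and suppose that $\#T\ge\ve kJ$. By \eqref{e:R} there is a value of $\cZ$, with this $s_0$ and $\cR$, for which $|S_\cZ(\phi)|^2>\delta/2$ and $\operatorname{col}(\cZ)\le A^{C_\ve}$, and for which every step of $V$ uses at least $\ve k/4$ registers of $T$. This $\cZ$ arises from a good pair. So $\cD$ contains at least $\ve km_2/5$ registers of $T$, and there are $\preceq J^{2km_2}$ choices for $\cZ$.

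The sum $S_\cZ(\phi)$ depends only on $\phi_\infty$ and on the $h_p$ in $\cR\cup\cD$. By orthogonality,
\[
\sum_{(h_p)_{p\mid D}}|S_\cZ(\phi)|^2\le\operatorname{col}(\cZ).
\]
So there are $\preceq1$ possibilities for $(h_p)_{p\mid D}$. We specify $\cZ$ and these $h_p$, and repeat.

After at most $5J/(\ve m_2)$ rounds, fewer than $\ve kJ$ registers remain. We specify the rest directly. The total number of choices is at most
\[
X^{2\ve+o(1)}\big(A^{O_\ve(1)}J^{2km_2}\big)^{5J/(\ve m_2)}\le X^{12\ve+O_\ve(1/m_2)+o(1)}\le X^{13\ve}.
\]
This proves the claim.

In \eqref{e:I2}, the discarded $s_0$ and the $\theta$ for which $z\theta$ is not bad contribute at most $\delta(\log X)^{O(1)}$. The terms with $z=0$ contribute at most $X^{-\ve+o(1)}$. For $z\ne0$, the $\theta$ for which $z\theta$ is bad have measure at most $X^{-1+O(\ve)}$. A given value of $(\be,y(s_0))$ has probability at most $J^{kJ}/\Pi\le X^{-1+O(\ve)}$, and a non-zero integer of size $X^{O(1)}$ has $X^{o(1)}$ factorisations $zy(s_0)$. So by \eqref{e:hor} the remaining contribution is at most
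\[
X^{-1+O(\ve)}\cdot X^{-1+O(\ve)}\cdot X^{-1}\cdot X^{3-c_0}=X^{-c_0+O(\ve)} .
\]
Since $\ve$ is small in terms of $c_0$, the proposition follows from \eqref{e:I}.
\end{proof}

\subsection{Weights coming from the linear forms}

\begin{proposition}\label{p:A}
Let $w\ge2P$ be a fixed power of $\log X$. Let
\[
W(E,\bv)=\1_{\bv\in\sqrt AX\Omega}\prod_{j\ge3}\lambda_j(\ell_j(\bv)),
\]
where $\lambda_{j_0}=\lambda-\Lambda_w$ for one index $j_0$, and every other $\lambda_j$ is $\lambda$ or $\Lambda_w$. Then $\fB_W(f_1,f_2)\ll(\log X)^Cw^{-c}$, where $C,c>0$ do not depend on $w$.
\end{proposition}

\begin{proof}
We divide each $\lambda_j$ by $(\log X)^3$, so that \eqref{e:I} applies.

\smallskip\noindent\emph{Step 1: removing $f$.}
Given $\cZ$, define a contraction on $\ell^2(\ZZ^2)$ by
\[
Th(x,z)=\EE[W_\varpi(x,z)h(x+Nz,z)\mid\cZ].
\]
With $h=f(s'_0;\cdot)$ we have $|I|\le(\log X)^{O(1)}\EE_\cZ\|Th\|$ and $\|Th\|^3\le\|h\|^2\|TT^*Th\|$. Take conditionally independent pairs $\varpi_1,\varpi_2,\varpi_3$, with shifts $N_1,N_2,N_3$. For any $h'$, a translation of $x$ gives
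\[
\langle TT^*Th,h'\rangle=\EE_{\varpi_2}\sum_{x,z}\EE_{\varpi_1,\varpi_3}h(x+(N_1-N_2)z,z)\,\overline{h'(x-N_3z,z)}\,\cK(\varpi_1,\varpi_3),
\]
where
\[
\cK(\varpi_1,\varpi_3)=W_{\varpi_1}(x-N_3z,z)\cdot(W_{\varpi_2}W_{\varpi_3})(x+(N_1-N_2-N_3)z,z).
\]
The factor $h$ does not involve $\varpi_3$, and $h'$ does not involve $\varpi_1$. We bound the operator norm of $\cK$ by its Schatten $4$-norm, and apply H\"older's inequality with \eqref{e:norms}. This gives $|I|^{12}\le(\log X)^{O(1)}I'$, where
\begin{equation}\label{e:I'}
I'=\EE\,\frac{y(s_0)}{X^2}\sum_{x,z}\cK(\varpi_1,\varpi_3)\cK(\varpi'_1,\varpi_3)\cK(\varpi_1,\varpi'_3)\cK(\varpi'_1,\varpi'_3).
\end{equation}
The expectation is over $\cZ$ and five conditionally independent pairs.

\smallskip\noindent\emph{Step 2: isolating one linear form.}
The sum in \eqref{e:I'} runs over a convex set containing $O(X^2/y(s_0))$ points. Each factor is a function of a non-zero multiple of some form $x-\tau z$, and we call $\tau\in\QQ$ its \emph{root}. In $W_\varpi$, let $\tau_0$ be the root of the factor $\lambda_{j_0}$ at the first edge of $V$. That edge determines the line $\fl=\alpha_1(a)^{-1}\ker\ell_{j_0}$, which does not contain $g_U\be$.

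For good $\varpi$ we have $\det\eta\ne1$, since some prime occurs exactly once in $V$ and $V'$. By \eqref{e:Ndef}, the vectors
\[
\tau_0\be+y(s_0)\be^*,\qquad(\tau_0+N)\be+y(s'_0)\be^*,\qquad N\be+(y(s'_0)-y(s_0))\be^*
\]
span the preimages under $g_U$ of the lines $\fl$, $\eta\fl$ and $(\eta-1)\QQ^2$. These lines depend only on $\cZ$. By Lemma \ref{l:good}(3), each of $\tau_0$, $\tau_0+N$ and $N$ takes any given value, with $\varpi$ good, with conditional probability at most $A^{-1}$.

We next show that, outside probability $O(e^{-k})$, no other factor of $W_\varpi$ has root $\tau_0$. This is clear for the other factors at the same edge. At a later edge of $\gamma$, equality of roots means that the new matrix $\alpha_i$ maps a line determined by the earlier steps to some $\ker\ell_j$. This determines $\alpha_i$ up to a scalar, and so determines its label. By Lemma \ref{l:step} it has probability at most $J^{-k}A^{o(1)}$, unless the state is poor. Earlier edges are treated by reversing time. Finally, fix $\gamma'$. Equality with one of its roots leaves $O(1)$ choices for $g_V\fl$, and there are $\preceq1$ choices for $\fl$. By Lemmas \ref{l:rigid} and \ref{l:good}(1), this occurs with $\varpi$ good with probability $\preceq J^{-km_2}$. That is at most $A^{-1}$, since $m_2$ is large.

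In \eqref{e:I'} we distinguish the corresponding factor of $W_{\varpi_2}$ in $\cK(\varpi_1,\varpi_3)$. Its root is $\tau_0(\varpi_2)+N_2-N_1+N_3$. We compare it with the other roots.
\begin{itemize}
\item Equality with a root from $W_{\varpi_1}$ or $W_{\varpi'_1}$ determines $\tau_0(\varpi_2)+N_2$ in terms of the other pairs.
\item Equality with a root from $W_{\varpi_3}$ or $W_{\varpi'_3}$ determines $\tau_0(\varpi_2)$.
\item Equality with a root from one of the other three copies of $W_{\varpi_2}$ determines $N'_1$ or $N'_3$.
\end{itemize}
So with an error $O(e^{-k})$ in $I'$, we may assume that the distinguished linear form $\psi(x,z)$ is proportional to none of the other $s=O(mn)$ forms.

\smallskip\noindent\emph{Step 3: box norms.}
Let $y$ be the product of the primes in the registers used by none of the ten walks. By \eqref{e:shear}, every root is $y$ times a rational number of height $A^{O_m(1)}$ which depends only on the base edges and the used registers. Thus the $j$th of the other forms vanishes at a vector $(yp_j,q_j)$, at which $\psi$ takes the value $d_jy\neq0$. Here $p_j,q_j,d_j$ are integers of size $A^{O_m(1)}$ which depend only on the same data.

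Translate $(x,z)$ by $\sum_jt_j(yp_j,q_j)$, with $|t_j|\le X/(yA^{C_1})$. For a large constant $C_1$, the boundary of the convex set contributes $O(A^{-1})$ to $I'$. Applying Cauchy's inequality $s$ times, we bound the mean over the $t_j$ by
\[
\square(\lambda-\Lambda_w;H_{1,y},\dots,H_{s,y})(\psi(x,z))^{1/2^s},
\]
with $H_{j,y}$ as in Lemma \ref{l:conc}. All the arguments here lie in $[1,X_1]$. By the triangle inequality for box norms, we may treat $(\lambda-\Lambda_R)\1_{[1,X_1]}$ and $\Lambda_R-\Lambda_w$ separately. By positivity we may then let $(x,z)$ run over the ellipse on which the vector at the distinguished edge is $O(\sqrt AX)$. By H\"older's inequality it suffices to bound the mean of $\square$.

For the first function, note that $\psi$ takes any given value on a proportion at most $A^{O_m(1)}/X$ of the ellipse. There are $A^{O_m(1)}$ choices of the base edges and used registers, and each full configuration has probability at most $\Pr(s_0)\le1/\Pi$. So Lemma \ref{l:conc} shows that the mean is $O(A^{-1})$.

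For the second function we fix the configuration and expand $\square$ into $2^{2^s}$ signed terms. The variables run over a convex set containing a cube of side $X^{\ve/2}$. So the fundamental lemma evaluates each term as its product of local densities over $p\le R$, with error $O(1/R)$. The factors with $p\le w$ are the same in every term, and their product is at most $(\log w)^{O(1)}$.

For $p>w$ the form $\psi$ is non-zero modulo $p$. Indeed, if $p$ divides the index of $\cL_E$ then $p\mid a_0b_0$, so that $p\nmid\ell_{j_0}(\bxi)$. The local factor is therefore $1+O(1/p)$. It is $1+O(p^{-2})$ unless $p\mid d_1\cdots d_s$, because otherwise the $2^s$ forms are pairwise independent modulo $p$. The product over $p>w$ is thus $1+O(w^{-1}\log X)$, and the main terms cancel. We conclude that $I'\ll(\log X)^{O(1)}w^{-1/2^s}$, as required.
\end{proof}

\section{Evaluation of the main term}\label{s:7}

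Let $w\ge2P$ be a fixed power of $\log X$ and put $\Psi=\ell_3\cdots\ell_n$. For $\bv\equiv\bv_0\bmod M_1$, the product $\prod_{j\ge3}\Lambda_w(\ell_j(\bv))$ is $C_w$ times the indicator that $\Psi(\bv)$ has no prime factor up to $w$. Here $1\le C_w\ll(\log w)^n$. Let $h=2\lceil(\log\log X)^2\rceil$ and consider Brun's weight
\[
\beta(\bv)=\1_{\bv\equiv\bv_0\bmod M_1}\sum_{d\mid\Psi(\bv)}\mu(d),
\]
where $d$ runs over products of at most $h$ primes not exceeding $w$. On the class of $\bv_0$, this weight majorises the indicator and differs from it by at most $2^{-h}\tau(\Psi(\bv))^2$.

\subsection{The singular series}

\begin{lemma}\label{l:main}
We have $\fB_\beta(\hat F_1,\hat F_2)\gg(\log X)^{-C_0}$, where $C_0$ does not depend on $w$.
\end{lemma}

\begin{proof}
We prove this for each edge $E$. Use the coordinates $(x,z)$ on $\cL_E$. The line $z=0$ contributes $X^{-\ve+o(1)}$. Fix $z$ with $0<|z|\le X^{\ve+o(1)}$, fix $\rho_i\in\cB_i$, and put $B=N(\rho_1)N(\rho_2)$. This integer is square-free, and its prime factors are too large to divide $M_1zy_E\Phi(\bxi)$. So the elements $u_i=\ell_i(\bu_i)/\rho_i$ are both integral exactly when $x=x_0+Bt$, for some $x_0$ and $t\in\ZZ$.

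Dividing $t$ into residue classes, we find that the sum over $t$ is
\begin{equation}\label{e:line}
\int_\RR\sigma^{(1)}_\infty(u_1/X_0)\sigma^{(2)}_\infty(u_2/X_0)\,dt\sum_{q_1,q_2\le Q}\EE_t\big[\beta(\bv)\chi^{(1)}_{q_1}(u_1)\chi^{(2)}_{q_2}(u_2)\big]+O(Q^{O(1)}).
\end{equation}
Here $\EE_t$ is the mean over $t\in\hat\ZZ$, and superscripts refer to the field $K_i$. The error is negligible after summing over $z,\rho_1,\rho_2$, since $c_4$ is small.

We first complete the series. Fix one of the $X^{o(1)}$ values of $d$ in $\beta$. Take absolute values of the terms, insert the factor $(q_1q_2)^{1/10}$, and sum over all $q_1,q_2$. This gives an Euler product, whose factors are of three kinds.

Suppose that $p\nmid M_1Bdzy_E\Phi_1(\bxi)\Phi_2(\bxi)$. Modulo $p$, the vector $\bv$ runs over a line missing the origin. So for each $t$ there is at most one pair $(i,\fp)$ with $\fp\mid p$ and $\fp\mid u_i$. If $p$ is inert in $K_i$, then $u_i$ is a unit and $\sigma_{p,\nu}^{(i)}(u_i)=1+O(p^{-2})$. Otherwise $u_i$ is equidistributed modulo each power of each $\fp$, and $\sigma_{p,\nu}^{(i)}$ is a product of two factors of mean $1$. Each factor is $1+O(1/p)$ unless $\fp\mid u_i$, and it differs from $1$ by $O(1/p)$ in mean. Therefore
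\begin{equation}\label{e:generic}
\EE_t\,\sigma^{(1)}_{p,\nu_1}(u_1)\sigma^{(2)}_{p,\nu_2}(u_2)=1+O(p^{-2})
\end{equation}
uniformly in $\nu_1,\nu_2$. By this and \eqref{e:chi}, a term with $\max(\nu_1,\nu_2)=\nu\ge1$ is $O(\nu^{O(1)}\min\{p^{-2},p^{1-\nu}\})$. The Euler factor is thus $1+O(p^{-7/5})$.

Suppose next that $p\mid dzy_E$ but $p\nmid M_1B\Phi_1(\bxi)\Phi_2(\bxi)$. The coefficient of $t$ in $u_i$ is a unit, so $\fp^\nu\mid u_i$ has probability at most $p^{-\nu}$. By \eqref{e:chi} the factor is $O(1)$, and these primes contribute $X^{o(1)}$ in all.

Finally, if $p^j$ exactly divides $M_1B\Phi_1(\bxi)\Phi_2(\bxi)$, with $j\ge1$, then the same argument bounds the factor by $p^{O(j)}$. These primes contribute $B_3^{O(1)}$.

Since $c_3$ is small in terms of $c_4$, the truncated series in \eqref{e:line} is $\mathfrak S+O(Q^{-1/20})$, where
\[
\mathfrak S=\lim_{T\to\infty}\EE_t\Big[\beta(\bv)\prod_{p\le T}\sigma_p^{(1)}(u_1)\sigma_p^{(2)}(u_2)\Big]\ge0 .
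\]
For a lower bound we may replace $\beta$ by the indicator that it majorises. This turns $\mathfrak S$ into a product of non-negative local factors.

Call $z$ \emph{suitable} if $aby_Ez\equiv\det(\bxi,\bv_0)\bmod M_1$ and no prime $p\nmid M_1$ divides both $z$ and $\Phi(\bxi)$. Since $\Phi(\bxi)\ll A^{O(1)}$, the suitable $z$ have density $\gg1/\log X$ in any interval of length $X^{\ve/2}$. For such $z$ the line meets the class of $\bv_0$. So the factors with $p\mid M_1$ are $\gg1$, by the choice of $M$. For $p\nmid M_1$ we check that the polynomial $N(u_1)N(u_2)\Psi(\bv)$ in $t$ is non-zero modulo $p$.
\begin{itemize}
\item If $p\nmid abBzy_E$, then $\bv$ runs over a line missing the origin.
\item If $p\mid zy_E$, then $\bv$ runs over the multiples of $\bxi$, and $p\nmid\Phi(\bxi)$.
\item If $p\mid a$, then $\bu_1$ runs over a line missing the origin. Also $\bv$ runs over the multiples of $\bxi$, and $p\nmid\Phi_i(\bxi)$ for $i\ne1$. The case $p\mid b$ is symmetric.
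\item If $p\mid N(\rho_i)$, then $\bv$ is a fixed non-trivial zero of $\Phi_i$ modulo $p$. So all the other linear factors of $\Phi$ are units. The coefficient of $t$ in $u_i$ is a unit at the prime above $p$ that divides $\rho_i$.
\end{itemize}
Since $\sigma_p^{(i)}\ge1-O(1/p)$ on units, each local factor with $p\nmid M_1$ is at least $1-O(1/p)$. This is at least $1/2$, because $M_1$ contains the small primes. For $p>X^2$ we use \eqref{e:generic}. Hence $\mathfrak S\ge(\log X)^{-O(1)}$ for suitable $z$, with an exponent independent of $w$.

The integrand in \eqref{e:line} is $\gg1$ when $\bv/(\sqrt AX)$ lies in a fixed small disc around $\bv_\infty$. So the integrals for suitable $z$ add up to $\gg X^2/(y(s_1)B\log X)$. Since $\sum_{\rho_1,\rho_2}B^{-1}\ge(\log X)^{-O(1)}$, the lemma follows.
\end{proof}

\subsection{Completion of the proof}
The constants have been chosen in the order $c_4,c_3,c_2,c_1,c_0,\ve,m_2,m_1$. We now take $w$ to be a sufficiently large power of $\log X$.

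In \eqref{e:N} we have $\bv\equiv\bu_1\bmod M_1$, so the congruence can be absorbed into $F_1$. By Proposition \ref{p:A} we may replace the factors $\lambda$ by $\Lambda_w$ one at a time, with error $O((\log X)^{-C_0-1})$. By Lemma \ref{l:div} and H\"older's inequality, passing to Brun's weight costs at most $2^{-h}(\log X)^{O(1)}$. Thus
\[
\cN=C_w\fB_\beta(F_1,F_2)+O((\log X)^{-C_0-1}).
\]

The term of $\beta$ indexed by $d$ is periodic in $\bv=\alpha_1(a)\bu_1$ modulo $dM_1$. Divide the edges according to the class of $\alpha_1(a)$ modulo $dM_1$, and expand in additive characters of $\bu_1$. This expresses $\beta$ as a sum of $w^{O(h)}=e^{o(k)}$ terms. Each is the product of a $1$-bounded function of $E$ and a character of $\bu_1$. Multiplication by a character preserves both admissibility and \eqref{e:hor}. So Lemma \ref{l:hor} and Proposition \ref{p:B} give
\[
\fB_\beta(F_1-\hat F_1,F_2)\ll e^{-ck/2},\qquad\fB_\beta(\hat F_1,F_2-\hat F_2)\ll e^{-ck/2}.
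\]
Together with Lemma \ref{l:main}, this shows that $\cN\gg(\log X)^{-C_0}$ for all large $X$ in our sequence. This proves Proposition \ref{p:main}, and with it Theorems \ref{t:HW} and \ref{t:fib}.

\end{document}
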